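\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{rem}{Remark}

\newcommand{\SL}{{\rm SL}}
\newcommand{\CT}{{\rm CT}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Bounds for the covering radius of extremal lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theta series of an even unimodular lattice counts lattice points in balls centered at the origin. We bound a weighted count in balls with arbitrary center, and use this to show that the covering radius $R$ of an extremal lattice of dimension $n \equiv 0 \pmod{24}$ satisfies
\[
  R^{2} < \frac{n}{12} + \frac{1}{2}.
\]
Up to the term $1/2$, this extends the theorem of Conway, Parker and Sloane on the Leech lattice to all such lattices. We obtain a similar bound for the remaining extremal lattices. In particular, every extremal lattice of dimension $48$ has $2 \leq R < 2.122$.
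\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Modular forms give very precise information about the distances from the origin to the points of a lattice. Let $L \subset \R^{n}$ be an even unimodular lattice, and put
\[
  Q(x) = \tfrac{1}{2}\langle x,x \rangle, \qquad k = n/2, \qquad \ell = \lfloor n/24 \rfloor .
\]
Then $4 \mid k$, and $\theta_{L}(z) = \sum_{\lambda \in L} q^{Q(\lambda)}$, where $q = e^{2\pi i z}$, is a modular form of weight $k$ for $\SL_{2}(\Z)$. By work of Siegel \cite{Sie}, the smallest squared length $\mu$ of a non-zero vector of $L$ is at most $2\ell+2$. The lattice is called extremal if $\mu = 2\ell+2$.

The best known examples are $E_{8}$ and the Leech lattice. In larger dimensions divisible by $24$, the examples include four lattices of dimension $48$ (see \cite{CS, Neb48}) and Nebe's lattice of dimension $72$ \cite{Neb72}. Mallows, Odlyzko and Sloane \cite{MOS} proved that the dimension of an extremal lattice is bounded, and Jenkins and Rouse \cite{JR} showed that it is at most $163264$.

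Much less is known about distances from other points of $\R^{n}$. The basic invariant is the covering radius
\[
  R(L) = \max_{x \in \R^{n}} \, \min_{\lambda \in L} |x - \lambda| .
\]
For example, the sphere packing given by $L$ has room for an additional sphere if and only if $R(L)^{2} \geq \mu$. For the Leech lattice, Norton \cite{Nor} obtained a bound of about $1.452$ by approximating $x$ with a point of $\frac{1}{2}L$. Conway, Parker and Sloane \cite{CPS} then proved that $R(L)^{2} = 2$, and Borcherds \cite{Bor85} found a conceptual proof. Both proofs depend on root systems that arise because $\mu = 4$, while the error in Norton's approximation grows with the dimension.

The corresponding problem for codes is easier. Delsarte's bound \cite{Del} shows that an extremal doubly even code of length $24\ell$, whose minimum distance is $4\ell+4$, has covering radius at most $4\ell$ (see \cite{AP}). This suggests that $R(L)^{2} \leq 2\ell$ for an extremal lattice of dimension $24\ell$. However, Delsarte's bound is the number of non-zero weights of the dual code, and a lattice has infinitely many norms. Banaszczyk's transference theorem \cite{Ban} gives $R(L)^{2} \leq n^{2}/(4\mu)$, which is about $3n$, and its asymptotic refinement gives about $0.3n$.

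In this paper we prove the bound suggested by codes, up to an additive constant. Write $s_{+} = \max(s,0)$, let $B_{W}$ be the $W$th Bernoulli number, and let
\[
  \Delta(z)^{-M} = q^{-M}\prod_{m=1}^{\infty}(1-q^{m})^{-24M} = \sum_{t \in \Z} c_{M}(t) q^{-t}.
\]
Thus $c_{M}(t) > 0$ for $t \leq M$, and $c_{M}(t) = 0$ for $t > M$. We begin with a bound that holds for every even unimodular lattice and every center.

\begin{thm}
\label{count}
Let $M \geq k/12$ be an integer, and put $W = 12M-k+2$. For all $x \in \R^{n}$,
\[
  \sum_{\lambda \in L} \sum_{t=1}^{M} c_{M}(t) \big(t - Q(\lambda+x)\big)_{+}^{W-1}
  \leq \frac{B_{W}}{2W} \sum_{\lambda \in L} c_{M}(Q(\lambda)).
\]
\end{thm}

For extremal lattices, we turn this upper bound into a lower bound for a similar sum. This gives our main result.

\begin{thm}
\label{main}
If $L$ is an extremal lattice of dimension $n \equiv 0 \pmod{24}$, then
\[
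  R(L)^{2} < \frac{n}{12} + \frac{1}{2} = \mu - \frac{3}{2}.
\]
In particular, no sphere can be added to the packing given by $L$.
\end{thm}

The same method applies in the other dimensions.

\begin{thm}
\label{other}
If $L$ is an extremal lattice of dimension $n \equiv 8$ or $16 \pmod{24}$, then $R(L)^{2} < \mu + 1$.
\end{thm}

\begin{rem}
The lattice $E_{8} \oplus E_{8}$ is extremal and has $R(L)^{2} = \mu$, so the last assertion of Theorem~\ref{main} does not hold in every dimension.
\end{rem}

In dimension $48$ we also prove a lower bound, which nearly determines the covering radius.

\begin{cor}
\label{small}
Every extremal lattice of dimension $48$ satisfies
\[
  2 \leq R(L) < \sqrt{9/2} = 2.121\ldots,
\]
and every extremal lattice of dimension $72$ satisfies $R(L) < \sqrt{13/2} = 2.549\ldots$.
\end{cor}

\begin{rem}
Thus Theorem~\ref{main} is within $1/2$ of the truth for $n = 24$ and $n = 48$. We do not know whether the term $1/2$ can be removed when $n > 24$. Our results do not lower the bound $163264$.
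\end{rem}

Our approach is to attach to each $x$ a weakly holomorphic modular form of weight $2$, built from the theta series of all the translates $L + ax$ with $a \in \Z$. As in Siegel's argument, the constant term of this form is zero. The result is an exact formula of the type found by Rademacher and Zuckerman \cite{RZ}. It expresses a known constant as a sum of weighted counts of lattice points near $x, 2x, 3x, \ldots$. We use Theorem~\ref{count} to show that the terms with $a \geq 2$ cannot account for this constant, and so there must be a lattice point near $x$.

The case $W = 2$ of Theorem~\ref{count} was suggested by the piecewise linear theta lifts of Borcherds \cite[Section 10]{Bor98}. Pairings with weight $2$ Eisenstein series are used in a related way by M\"oller and Scheithauer \cite{MS}. Our proofs do not depend on these papers.

The paper is organized as follows. Section~\ref{prelim} contains the background on modular forms and the exact formula. Theorems~\ref{count}, \ref{main} and \ref{other} are proved in Sections~\ref{pfcount}, \ref{pfmain} and \ref{pfother}, and Corollary~\ref{small} is proved in Section~\ref{pfsmall}.

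\section{Preliminaries}
\label{prelim}

Write $e(s) = e^{2\pi i s}$ and $q^{s} = e(sz)$, and let $\CT$ denote the constant term of a $q$-series. By the residue theorem, $\CT(H) = 0$ for every weakly holomorphic modular form $H$ of weight $2$ for $\SL_{2}(\Z)$.

Let $E_{W} = 1 - \frac{2W}{B_{W}}\sum_{j \geq 1}\sigma_{W-1}(j)q^{j}$. Since $E_{2}$ is the logarithmic derivative of $\Delta$, we have
\begin{equation}
\label{E2}
  E_{2}\Delta^{-M} = \sum_{t} \frac{t}{M} c_{M}(t) q^{-t}.
\end{equation}
Comparing coefficients gives
\begin{equation}
\label{ratio}
  c_{M}(0) = 24\sum_{j \geq 1}\sigma_{1}(j)c_{M}(j), \qquad
  c_{M}(t) \geq 24\,c_{M}(t+1) \quad (t \geq 0).
\end{equation}

We call a family of holomorphic functions $F_{a,b}$ on the upper half plane, indexed by $(a,b) \in \Z^{2}$, a \emph{system of weight $w$} if $F_{a,b}|_{w}\gamma = F_{(a,b)\gamma}$ for all $\gamma \in \SL_{2}(\Z)$. Equivalently,
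\[
  F_{a,b}(z+1) = F_{a,a+b}(z), \qquad F_{a,b}(-1/z) = z^{w}F_{b,-a}(z).
\]
For any $x \in \R^{n}$, Poisson summation shows that the functions
\[
  \theta_{a,b}(z) = \sum_{\lambda \in L} e\big(b\langle \lambda,x \rangle + abQ(x)\big) q^{Q(\lambda+ax)}
\]
form a system of weight $k$, and that $|\theta_{a,b}(z)| \leq \theta_{L}(i\,{\rm Im}\,z)$.

\begin{lem}
\label{unfold}
Let $W \geq 4$ be even. Suppose that $\Phi_{a,b} = \sum_{t} \phi_{a,b}(t)q^{-t}$ is a system of weight $2-W-k$ which depends only on $(a,b)$ modulo $4$, where $t$ runs over a subset of $\frac{1}{4}\Z$ that is bounded above. Then
\begin{multline*}
  \sum_{b=1}^{\infty}\frac{\CT(\theta_{0,b}\Phi_{0,b})}{b^{W}}
  = -\frac{(2\pi i)^{W}}{(W-1)!}\sum_{a=1}^{\infty}\frac{1}{a^{W}}
  \sum_{\lambda,t}\big(t-Q(\lambda+ax)\big)_{+}^{W-1} \\
  \times \sum_{b=0}^{a-1}\phi_{a,b}(t)\,e\!\left(\frac{b(t-Q(\lambda))}{a}\right).
\end{multline*}
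\end{lem}

\begin{proof}
By the bound on $\theta_{a,b}$, the series
\[
  H(z) = \frac{1}{2}\sum_{(a,b) \neq (0,0)}\frac{\theta_{a,b}(z)\Phi_{a,b}(z)}{(az+b)^{W}}
\]
converges absolutely to a weakly holomorphic modular form of weight $2$. Its integral from $i$ to $i+1$ is therefore zero. The pairs $\pm(a,b)$ give equal terms, and those with $a = 0$ contribute the left side of the formula.

For $a \geq 1$, the terms with $b$ in a fixed class modulo $a$ are the integer translates of one function, so they combine to give an integral over $\R+i$. We evaluate it term by term, using
\[
  \int_{\R+i}\frac{e(-sz)}{(az+b)^{W}}\,dz = \frac{(2\pi i)^{W}}{(W-1)!}\cdot\frac{s_{+}^{W-1}}{a^{W}}\,e(sb/a)
\]
with $s = t-Q(\lambda+ax)$. The lemma follows because
\[
  sb/a + b\langle\lambda,x\rangle + abQ(x) = b(t-Q(\lambda))/a. \qedhere
\]
\end{proof}

We will construct a second system from the classical series
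\[
  \vartheta(z) = \sum_{m \in \Z}(-1)^{m}q^{m^{2}} = \prod_{m=1}^{\infty}\frac{1-q^{m}}{1+q^{m}}, \qquad
  \psi(X) = \sum_{m=0}^{\infty}X^{\frac{m(m+1)}{2}} = \prod_{m=1}^{\infty}\frac{1-X^{2m}}{1-X^{2m-1}}.
\]
The products show that these functions do not vanish, and that $1/\vartheta$ and $1/\psi(-X)$ have non-negative coefficients. Jacobi's inversion formula gives
\[
  g(z) := z^{-2}\vartheta(-1/z)^{4} = -4q^{1/4}\psi(q^{1/2})^{4}.
\]
Define
\[
  g_{a,b}(z) = \begin{cases}
    g(z+ab) & \text{if $a$ is odd},\\
    (-1)^{a/2}\vartheta(z)^{4} & \text{if $a$ is even and $b$ is odd},\\
    0 & \text{if $a$ and $b$ are even}.
  \end{cases}
\]
This is a system of weight $2$. Indeed, all the rules follow from $g(z+2) = -g(z)$, except the rule for $z \mapsto -1/z$ when $ab$ is odd. That case follows from the periodicity of $\vartheta$ and the fact that $z \mapsto -1/(z+1)$ has order $3$.

Finally, we will use the Hauptmodul for $\Gamma_{0}(2)$ given by
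\[
  T(z) = \frac{\Delta(2z)}{\Delta(z)} = q\prod_{m=1}^{\infty}(1-q^{2m-1})^{-24} = q + 24q^{2} + 300q^{3} + \cdots.
\]
It satisfies $T(-1/z) = 2^{-12}/T(z/2)$, and its value at the elliptic point is $-1/64$.

\section{Proof of Theorem~\ref{count}}
\label{pfcount}

Let $S(x)$ be the left side of the inequality, and put
\[
  Z = \CT(\theta_{L}\Delta^{-M}) = \sum_{\lambda}c_{M}(Q(\lambda)).
\]
Note that $W \equiv 2 \pmod{4}$, and that $|\CT(\theta_{0,b}\Delta^{-M})| \leq Z$ for all $b$.

Suppose first that $W \geq 6$, and apply Lemma~\ref{unfold} with $\Phi_{a,b} = \Delta^{-M}$. The inner sum on $b$ is either $0$ or $a\,c_{M}(t)$, so every term on the right side is non-negative. Keeping only $a = 1$ gives
\[
  \frac{(2\pi)^{W}}{(W-1)!}S(x) \leq \zeta(W)Z.
\]
By Euler's formula for $\zeta(W)$, this is the desired bound.

If $W = 2$, the series $H$ does not converge absolutely, and we use the Weierstrass $\wp$-function instead. Since $S$ is continuous, we may assume that $x \in \Q \otimes L$. Choose $N \geq 3$ with $Nx \in L$ and $NQ(x) \in \Z$. Then $\theta_{a,b}$ depends only on $(a,b)$ modulo $N$. For $(a,b) \not\equiv (0,0) \pmod{N}$, the functions
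\[
  \wp_{a,b}(z) = (2\pi i)^{-2}\,\wp\!\left(\frac{az+b}{N};\Z z+\Z\right)
\]
transform as a system of weight $2$. Therefore
\begin{equation}
\label{wp}
  \sum_{\substack{0 \leq a,b < N\\ (a,b) \neq (0,0)}}\CT\big(\theta_{a,b}\,\Delta^{-M}\,\wp_{a,b}\big) = 0.
\end{equation}
The standard Fourier expansions are
\[
  \wp_{0,b} = \frac{E_{2}}{12} - \frac{1}{4\sin^{2}(\pi b/N)} + \sum_{m,d \geq 1}2d\cos(2\pi db/N)q^{md}
\]
and, for $0 < a < N$,
\[
  \wp_{a,b} = \frac{E_{2}}{12} + \sum_{m \geq 0}\sum_{d \geq 1}d\left(e\!\left(\frac{db}{N}\right)q^{d(m+a/N)} + e\!\left(-\frac{db}{N}\right)q^{d(m+1-a/N)}\right).
\]

Since $\sum_{b=1}^{N-1}\sin^{-2}(\pi b/N) = (N^{2}-1)/3$, the terms of \eqref{wp} with $a = 0$ contribute at least $-N^{2}Z/12 - O(N)$. The implied constant depends only on $L$.

Now fix $a \neq 0$ and expand. Summing over $b$ replaces each root of unity with $0$ or $N$. By \eqref{E2}, the coefficient of $q^{-t}$ in $E_{2}\Delta^{-M}$ is non-negative when $t \geq 0$. Hence every resulting contribution to \eqref{wp} is non-negative.

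Consider the terms $d\,e(db/N)q^{d/N}$ of $\wp_{1,b}$. Such a term contributes when $d/N = t-Q(\lambda+x)$. In this case $\langle\lambda,x\rangle + Q(x) + d/N = t-Q(\lambda)$ is an integer, so the sum on $b$ is $N$. Together these terms contribute $N^{2}S(x)$. By the symmetry $(a,b) \mapsto (-a,-b)$, we obtain the same amount from $a = N-1$. Thus
\[
  2N^{2}S(x) \leq N^{2}Z/12 + O(N).
\]
We may replace $N$ with any of its multiples, and so $S(x) \leq Z/24$. This proves Theorem~\ref{count}.

\section{Proof of Theorem~\ref{main}}
\label{pfmain}

We start with an identity that holds for an extremal lattice $L$ of any dimension. Let $h$ be a positive multiple of $4$ such that $W = 12\ell-k+h/2+2 \geq 4$. Define $\alpha(t)$, $\beta(t)$ and $K$ by
\begin{gather*}
  \frac{q^{-h/16}}{\Delta^{\ell}\,\psi(q^{1/2})^{h}} = \sum_{t}\alpha(t)q^{-t}, \qquad
  \frac{1}{\Delta^{\ell}\vartheta^{h}} = \sum_{t}\beta(t)q^{-t},\\
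  K = \frac{(2\pi)^{W}}{(W-1)!\,(1-2^{-W})\zeta(W)}.
\end{gather*}
For odd $a \geq 1$ and for $d \geq 1$, put
\begin{align*}
  U_{a}(x) &= \frac{K}{2^{h/2}}\sum_{\substack{\lambda,t\\ a \mid 4t-4Q(\lambda)}}\alpha(t)\big(t-Q(\lambda+ax)\big)_{+}^{W-1},\\
  V_{d}(x) &= \frac{K}{2^{W}}\sum_{\substack{\lambda,t\\ d \mid t-Q(\lambda)}}(-1)^{(t-Q(\lambda))/d}\beta(t)\big(t-Q(\lambda+2dx)\big)_{+}^{W-1}.
\end{align*}

Apply Lemma~\ref{unfold} with $\Phi_{a,b} = \Delta^{-\ell}g_{a,b}^{-h/4}$, taking $\Phi_{a,b} = 0$ when $a$ and $b$ are even. Since $L$ is extremal, $\theta_{0,b} = 1+O(q^{\ell+1})$, so the left side is $(1-2^{-W})\zeta(W)\beta(0)$.

If $a$ is odd, then $\phi_{a,b}(t) = (-4)^{-h/4}\alpha(t)e(-abt)$ and $(1-a^{2})t \in \Z$. The roots of unity in the sum on $b$ add up to $a$ if $a \mid 4t-4Q(\lambda)$, and to $0$ otherwise. If $a = 2d$, only odd $b$ occur. The roots of unity then add up to $(-1)^{(t-Q(\lambda))/d}d$ if $d \mid t-Q(\lambda)$, and to $0$ otherwise. Since $-i^{W} = (-1)^{h/4}$, we obtain
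\begin{equation}
\label{identity}
  \beta(0) = \sum_{a \text{ odd}}\frac{U_{a}(x)}{a^{W-1}} + \sum_{d=1}^{\infty}(-1)^{(d+1)h/4}\frac{V_{d}(x)}{d^{W-1}}
\end{equation}
for every $x \in \R^{n}$.

\begin{lem}
\label{criterion}
Let $\delta = 3^{1-W}+5^{1-W}+7^{1-W}+\cdots$. Suppose that for all $x$ and all odd $a \geq 3$,
\[
  \sum_{d=1}^{\infty}\frac{|V_{d}(x)|}{d^{W-1}} \leq A, \qquad -B \leq U_{a}(x) \leq U_{1}(ax)+B'.
\]
If $(1-\delta)\beta(0) > (1+\delta)A+\delta^{2}B+\delta B'$, then $R(L)^{2} < 2\ell+h/8$.
\end{lem}

\begin{proof}
Equation \eqref{identity} gives $U_{1}(y) \leq \beta(0)+A+\delta B$ for all $y$. Using this with $y = ax$, and applying \eqref{identity} again, we get
\[
  U_{1}(x) \geq \beta(0) - A - \delta\big(\beta(0)+A+\delta B+B'\big) > 0.
\]
Since $\alpha(t) = 0$ for $t > \ell+h/16$, some $\lambda \in L$ has $Q(\lambda+x) < \ell+h/16$.
\end{proof}

For the rest of this section, let $n = 24\ell$ and $h = 4$, so that $W = 4$ and $K = 256$. Put $C = c_{\ell}(0)/24$.

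For $j \geq 1$, the coefficient of $q^{j}$ in $\vartheta^{-4}$ is at least that in $(1+q)^{4}/(1-q)^{4}$, which is $8j(j^{2}+2)/3 \geq 8\sigma_{1}(j)$. It follows from \eqref{ratio} that
\begin{equation}
\label{mainterm}
  \beta(0) \geq 24C+8C = 32C.
\end{equation}

To bound the other terms, we first remove the dependence on $\ell$. By \eqref{ratio}, the numbers $\omega(j) = c_{\ell}(j)-24c_{\ell}(j+1)$ are non-negative for $j \geq 0$, and
\[
  \Delta^{-\ell} = \sum_{j=0}^{\ell}\omega(j)\frac{q^{-j}}{1-24q} + O(q).
\]
The term $O(q)$ does not affect $\alpha(t)$ or $\beta(t)$ for $t > 0$. Write
\[
  \frac{\vartheta^{-4}}{1-24q} = \sum_{i=0}^{\infty}f_{i}(24q)^{i}, \qquad
  \frac{\psi(q^{1/2})^{-4}}{1-24q} = \sum_{i=0}^{\infty}(u_{i}-v_{i}q^{1/2})(24q)^{i}.
\]
The sequences $f_{i}$, $u_{i}$ and $v_{i}$ are non-decreasing, with
\[
  f_{0} = 1, \quad f_{1} = \tfrac{4}{3}, \quad u_{0} = 1, \quad u_{1} = \tfrac{17}{12}, \quad v_{0} = 4.
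\]
The limit of $f_{i}$ is the value of $\vartheta^{-4}$ at $q = 1/24$, which is less than $(12/11)^{4}$. The limit of $v_{i}$ is the value of $(\psi(-X)^{-4}-\psi(X)^{-4})/(2X)$ at $X = 24^{-1/2}$, which is $5.238\ldots$. Hence for all $i$,
\[
  f_{i} < \tfrac{17}{12}, \qquad v_{i} < \tfrac{21}{4}, \qquad u_{i} \geq v_{i}/4.
\]

For a real number $D$ and $i \geq 0$, define
\begin{align*}
  G(D) &= \sum_{i \geq 0}24^{i}(D-i)_{+}, & X_{i} &= 24^{i}f_{i}\,(D-i)_{+}^{3},\\
  P_{i} &= 24^{i}u_{i}\,(4D-4i+1)_{+}^{3}, & N_{i} &= 24^{i}v_{i}\,(4D-4i-1)_{+}^{3}.
\end{align*}
Theorem~\ref{count} with $M = \ell$ says that
\begin{equation}
\label{budget}
  \sum_{\lambda,j}\omega(j)\,G\big(j-Q(\lambda+y)\big) \leq C \qquad \text{for all } y \in \R^{n}.
\end{equation}

\begin{lem}
\label{rays}
The following hold for every real $D$.
\begin{enumerate}
\item[(a)] $\left|\sum_{i}(-1)^{i}X_{i}\right| \leq G(D)$.
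\item[(b)] The sequence $X_{i}$ is unimodal, and $X_{i} \leq \frac{17}{13}G(D)$ for all $i$.
\item[(c)] $\sum_{i}N_{i} \leq 231\,G(D)$.
\item[(d)] If $I$ is a residue class modulo some $a \geq 3$, then
\[
  \sum_{i}N_{i} - \sum_{i \notin I}P_{i} \leq 160\,G(D).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Parts (a) and (b) are clear if $D \leq 1$. Otherwise write $D = m+s$ with $m \geq 1$ an integer and $0 < s \leq 1$. Put $G' = 24^{1-m}G(D)$ and
\[
  X'_{r} = 24^{1-m}X_{m-r} = 24^{1-r}f_{m-r}(s+r)^{3} \qquad (0 \leq r \leq m),
\]
with $X'_{r} = 0$ for $r > m$. Then $X'_{1} \geq X'_{2} \geq \cdots$, which proves unimodality. If $m = 1$, then
\[
  G' = 1+25s, \qquad X'_{0} = 32s^{3}, \qquad 8s^{3} \leq X'_{1} \leq 1+7s,
\]
and both (a) and (b) follow. If $m \geq 2$, then
\[
  G' \geq \tfrac{13}{12}+25s, \qquad X'_{0} \leq 34s^{3}, \qquad X'_{1} \leq \tfrac{17}{12}(1+7s),
\]
which gives (b). We also have
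\[
  X'_{1}-X'_{2} \geq \tfrac{4}{3}\left((1+s)^{3}-\tfrac{1}{24}(2+s)^{3}\right) \geq 9s^{3}.
\]
Moreover $X'_{2}-X'_{3} \geq \frac{1}{3}$. This is clear for $m = 2$, while for $m \geq 3$ we have $X'_{2} \geq \frac{4}{9}$ and $X'_{3} \leq \frac{9}{64}X'_{2}$. Therefore
\[
  9s^{3} \leq X'_{1}-X'_{2}+X'_{3}-\cdots \leq \tfrac{13}{12}+10s.
\]
Together with $0 \leq X'_{0} \leq 34s^{3}$, this gives (a).

We turn to (c) and (d). If $D \leq 1/4$, every $N_{i}$ is zero. If $1/4 < D \leq 3/4$, then $\sum N_{i} = N_{0} \leq 32 < 160D$. Otherwise write $4D+1 = 4m+w$ with $m \geq 1$ an integer and $0 < w \leq 4$. Rescaling and reindexing as before, we have
\[
  P'_{r} = 24^{1-r}u_{m-r}(w+4r)^{3}, \qquad N'_{r} = 24^{1-r}v_{m-r}(w+4r-2)_{+}^{3}
\]
for $0 \leq r \leq m$, and
\[
  G' \geq J(w) := \tfrac{1}{4}(w+3)+6(w-1)_{+}.
\]
Bounding the terms with $r \geq 3$ by a geometric series of ratio $(7/5)^{3}/24$ gives
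\[
  \sum_{r}N'_{r} \leq F(w) := \frac{21}{4}\left(24(w-2)_{+}^{3}+(w+2)^{3}+\frac{(w+6)^{3}}{24}+\frac{(w+10)^{3}}{500}\right).
\]
The function $F$ is convex, and $J$ is linear on $[0,1]$ and on $[1,4]$. At $w = 0, 1, 4$, the values of $F$ are less than $100$, $231$, $2390$, and those of $J$ are $\frac{3}{4}$, $1$, $\frac{79}{4}$. This proves (c).

The class $I$ contains at most one of any three consecutive integers, and $P'_{1} \geq P'_{2}$. So the rescaled sum of the $P_{i}$ with $i \notin I$ is at least
\[
  P'_{2}+\min(P'_{0},P'_{1}) \geq P'_{2}+\min\big(34w^{3},(w+4)^{3}\big) \geq P'_{2}+34\min(w,1)^{3}.
\]
Since $u_{i} \geq v_{i}/4$, we have
\[
  N'_{2}-P'_{2} \leq \frac{21}{4}\left(\frac{(w+6)^{3}}{24}-\frac{(w+8)^{3}}{96}\right).
\]
The right side is positive, so this also holds when $m = 1$. After rescaling, the left side of (d) is thus at most $F(w)-\frac{7}{128}(w+8)^{3}-34\min(w,1)^{3}$, and this is at most
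\[
  72+80w+35w^{2}+6w^{3}+126(w-2)_{+}^{3}-34\min(w,1)^{3}.
\]
On $[0,1]$ this is at most $160J(w) = 120+40w$, because $40w+35w^{2}-28w^{3}$ increases to $47$ there. On $[1,4]$ it is convex with endpoint values $159$ and $2310$, while $160J$ has endpoint values $160$ and $3160$. This proves (d).
\end{proof}

We now check the hypotheses of Lemma~\ref{criterion}. The contribution of a pair $(\lambda,j)$ to $V_{d}(x)$ is $16\omega(j)$ times an alternating sum of the $X_{i}$, where $i$ runs over a residue class modulo $d$ and $D = j-Q(\lambda+2dx)$. An alternating sum of a non-negative unimodal sequence is bounded in absolute value by its largest term. Hence (a), (b) and \eqref{budget} give $|V_{1}| \leq 16C$ and $|V_{d}| \leq 16\cdot\frac{17}{13}C$. Since
\[
  16\left(1+\tfrac{17}{13}(\zeta(3)-1)\right) < 20.23,
\]
we may take $A = 20.23\,C$.

The contribution of $(\lambda,j)$ to $U_{1}(ax)$ is $\omega(j)\sum_{i}(P_{i}-N_{i})$, with $D = j-Q(\lambda+ax)$. Its contribution to $U_{a}(x)$ is obtained by keeping only the $P_{i}$ with $i$ in one residue class modulo $a$, and likewise for the $N_{i}$. By (c), (d) and \eqref{budget}, we may take $B = 231C$ and $B' = 160C$.

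Finally, $\delta = \frac{7}{8}\zeta(3)-1 < 0.0518$, and so \eqref{mainterm} gives
\[
  (1+\delta)A+\delta^{2}B+\delta B' < 30.19\,C < 30.34\,C < (1-\delta)\beta(0).
\]
Lemma~\ref{criterion} shows that $R(L)^{2} < 2\ell+\frac{1}{2}$. This proves Theorem~\ref{main}.

\section{Proof of Theorem~\ref{other}}
\label{pfother}

We apply Lemma~\ref{criterion} with $h = 24$. Put $M = \ell+1$ and $c(t) = c_{M}(t)$. Then $W = 12M-k+2$, which is $10$ if $n \equiv 8 \pmod{24}$ and $6$ if $n \equiv 16 \pmod{24}$. The product formulas give
\[
  \sum_{t}\beta(t)q^{-t} = T\Delta^{-M}, \qquad
  \sum_{t}\alpha(t)q^{-t} = \Delta^{-M}q^{-1/2}\prod_{m=1}^{\infty}(1-q^{m-1/2})^{24}.
\]
Thus $\alpha(t) \geq 0$ for $t \notin \Z$. The classical relation between the Weber functions,
\[
  q^{-1/2}\prod_{m=1}^{\infty}(1+q^{m-1/2})^{24} - q^{-1/2}\prod_{m=1}^{\infty}(1-q^{m-1/2})^{24} = 48+4096\,T,
\]
shows that $\alpha(t) = -24c(t)-2048\beta(t)$ for $t \in \Z$.

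To compare $\beta(t)$ with $c(t)$, we show that $c(t+1)/c(t)$ is non-increasing for $0 \leq t \leq M$. Put $y_{i} = c(M-i+1)/c(M-i)$ for $0 \leq i \leq M$, and $y_{i} = 0$ for $i < 0$. Then $y_{i} \leq 1/24$, and \eqref{E2} gives
\[
  y_{i}D_{i} = \frac{i}{24M}, \qquad D_{i} = 1+\sum_{j \geq 2}\sigma_{1}(j)\,y_{i-1}\cdots y_{i-j+1}.
\]
Suppose that $0 \leq i < M$, and that $0 \leq y_{j}-y_{j-1} \leq 1/(24M)$ for all $j \leq i$. Since $\sum_{j \geq 2}\sigma_{1}(j)(j-1)24^{2-j} < 4$, we have $0 \leq D_{i+1}-D_{i} \leq 4/(24M)$. The relation
\[
  (y_{i+1}-y_{i})D_{i+1} = \frac{1}{24M}-y_{i}(D_{i+1}-D_{i})
\]
now gives $0 \leq y_{i+1}-y_{i} \leq 1/(24M)$, and the claim follows by induction.

Let $\rho = \beta(0)/c(0)$. Since $T$ has non-negative coefficients, the claim implies that $\beta(t) \leq \rho\,c(t)$ for $t \geq 0$. The coefficient of $q^{j}$ in $T$ is at least that in $q/(1-q)^{3}$, and hence at least $\sigma_{1}(j)$. So \eqref{ratio} gives $\rho \geq 1/24$. It follows that $|\alpha(t)| \leq 2624\rho\,c(t)$ for integers $t \geq 0$.

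Next, $\CT(\theta_{L}E_{W}\Delta^{-M}) = 0$ and $\theta_{L} = 1+O(q^{M})$. The right side in Theorem~\ref{count} is therefore
\[
  \sum_{t \geq 1}\sigma_{W-1}(t)c(t) =: \kappa\,c(0).
\]
We obtain an upper bound for $U_{a}(x)$ by keeping all the positive terms of $U_{1}(ax)$, and a lower bound by keeping all the negative terms. By Theorem~\ref{count}, we may take
\[
  A = \frac{K\zeta(W-1)}{2^{W}}\,\kappa\beta(0), \qquad B = B' = \frac{2624K}{2^{12}}\,\kappa\beta(0).
\]
It remains to check that $(1+\delta)(A+\delta B) < (1-\delta)\beta(0)$.

If $W = 10$, then $K = 8192/31$ and $\delta < 0.000052$. By \eqref{ratio},
\[
  \kappa \leq \zeta(9)\sum_{t \geq 1}t^{9}24^{-t} < 3.5.
\]
Hence $(1+\delta)(A+\delta B) < 0.94\beta(0)$, which suffices.

If $W = 6$, then $K = 512$ and $\delta < 0.00453$. Write
\[
  \frac{1}{E_{2}}\left(\frac{1}{10}-\sum_{t \geq 1}\sigma_{5}(t)q^{t}\right) = \sum_{t \geq 0}r_{t}q^{t}.
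\]
The first five coefficients are $0.1$, $1.4$, $7.8$, $53.6$ and $942.2$. As long as $r_{0},\ldots,r_{t}$ are non-negative, we have $r_{t+1} \geq 24r_{t}-\zeta(5)(t+1)^{5}$. By induction, $r_{t} \geq t^{5}/2$ for all $t \geq 4$. Multiplying by \eqref{E2} and taking constant terms gives
\[
  \left(\frac{1}{10}-\kappa\right)c(0) = \sum_{t \geq 0}\frac{t}{M}c(t)r_{t} \geq 0.
\]
Thus $\kappa \leq 1/10$, and $(1+\delta)(A+\delta B) < 0.983\beta(0) < (1-\delta)\beta(0)$.

In both cases Lemma~\ref{criterion} gives $R(L)^{2} < 2\ell+3$. This proves Theorem~\ref{other}.

\section{Proof of Corollary~\ref{small}}
\label{pfsmall}

The upper bounds follow from Theorem~\ref{main}. Let $L$ be extremal of dimension $48$, so that
\[
  \theta_{L} = 1+52416000q^{3}+39007332000q^{4}+6609020221440q^{5}+\cdots.
\]
We will find a point of $\frac{1}{2}L$ at distance at least $2$ from $L$. For $v \in L$, let $b_{j}$ be the number of $w \in v+2L$ with $Q(w) = j$, and put
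\[
  Y(v) = \frac{1}{512}\sum_{Q(\lambda)=3}(-1)^{\langle\lambda,v\rangle}.
\]

We first express $Y(v)$ in terms of the $b_{j}$. Suppose that $v \notin 2L$, take $x = v/2$, and let $\epsilon \in \{0,1\}$ be the parity of $Q(v)$. Then $\theta_{2,1} = (-1)^{\epsilon}\theta_{0,1}$, so $\theta_{0,1}$ is a modular form for $\Gamma_{0}(2)$ with a character of order $1+\epsilon$. The square of $\theta_{0,1}/\vartheta^{48}$ is therefore a polynomial in $T$, and its roots other than $-1/64$ have even multiplicity. Hence
\[
  \theta_{0,1} = 1+512Y(v)q^{3}+\cdots = \vartheta^{48}(1+64T)^{\epsilon/2}\sum_{i}p_{i}T^{i},
\]
where the sum is finite. Since $\vartheta^{-48} = 1+96T+2400T^{2}+12800T^{3}+\cdots$, we find that $p_{3} = 512(Y(v)+25)$ if $\epsilon = 0$, and $p_{3} = 512(Y(v)+3)$ if $\epsilon = 1$.

Replacing $z$ with $-1/z$ and writing $X = q^{1/2}$, we get
\[
  \sum_{j}b_{j}X^{j/2} = \sum_{i}p_{i}\,2^{24-12i-3\epsilon}X^{6-i-\epsilon/2}\big(1+(48-24i+20\epsilon)X+\cdots\big).
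\]
As $b_{0} = b_{1} = b_{2} = 0$, only $i \leq 4$ occur. Comparing the next two coefficients gives
\begin{equation}
\label{Y}
  Y(v) = \begin{cases}
    8(b_{6}+48b_{4})-25 & \text{if } \epsilon = 0,\\
    64(b_{5}+28b_{3})-3 & \text{if } \epsilon = 1.
  \end{cases}
\end{equation}

If $w \equiv w' \pmod{2L}$ and $w \neq \pm w'$, the parallelogram law gives $Q(w)+Q(w') \geq 12$. So each pair $\pm w$ with $Q(w) = 3$, $4$ or $5$ is the only pair in its class with $Q \leq 6$. By \eqref{Y}, the values of $Y$ on these classes are $3581$, $743$ and $125$, respectively. There are $2^{47}-2^{23}$ classes with $\epsilon = 1$, and on the remaining ones $Y = -3$.

Next we compute the first three moments of $Y$ over $L/2L$. The mean of $(512Y)^{r}$ is the number of $r$-tuples of minimal vectors with sum in $2L$. Put $N = 52416000$. This number is $0$ for $r = 1$ and $2N$ for $r = 2$.

For $r = 3$, one of $\lambda_{1} \pm \lambda_{2}$ has $Q \leq 6$, and so it equals $\pm\lambda_{3}$. The number of triples is thus $4Nm_{3}$, where $m_{3}$ counts the minimal vectors having inner product $3$ with a given one. Venkov \cite{Ven} proved that the minimal vectors form a spherical $11$-design. Summing $s^{2}(s^{2}-1)(s^{2}-4)$ over the inner products $s \in \{0,\pm1,\pm2,\pm3,\pm6\}$ therefore gives $80640+720m_{3} = \frac{33}{65}N$, and so $m_{3} = 36848$.

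The first three moments of $Y$ are thus $0$, $399.90\ldots$ and $57560.9\ldots$. It follows that the mean of
\[
  (Y+9)(Y-30)^{2} = Y^{3}-51Y^{2}+360Y+8100
\]
is less than $45300$. On the other hand, the four types of classes described above contribute more than
\[
  4200+26450+14180+3180 > 48000
\]
to this mean. Hence some class has $Y(v) < -9$. This class is non-zero, and \eqref{Y} shows that it has $\epsilon = 0$ and $b_{4} = b_{6} = 0$. Every vector in it has $Q \geq 8$, and so $v/2$ is at distance at least $2$ from $L$. This proves Corollary~\ref{small}.

\begin{thebibliography}{99}

\bibitem{AP} E. F. Assmus, Jr. and V. Pless, \emph{On the covering radius of extremal self-dual codes}, IEEE Trans. Inform. Theory \textbf{29} (1983), 359--363.

\bibitem{Ban} W. Banaszczyk, \emph{New bounds in some transference theorems in the geometry of numbers}, Math. Ann. \textbf{296} (1993), 625--635.

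\bibitem{Bor85} R. E. Borcherds, \emph{The Leech lattice}, Proc. Roy. Soc. London Ser. A \textbf{398} (1985), 365--376.

\bibitem{Bor98} R. E. Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. \textbf{132} (1998), 491--562.

\bibitem{CPS} J. H. Conway, R. A. Parker, and N. J. A. Sloane, \emph{The covering radius of the Leech lattice}, Proc. Roy. Soc. London Ser. A \textbf{380} (1982), 261--290.

\bibitem{CS} J. H. Conway and N. J. A. Sloane, \emph{Sphere packings, lattices and groups}, third ed., Springer, New York, 1999.

\bibitem{Del} P. Delsarte, \emph{Four fundamental parameters of a code and their combinatorial significance}, Information and Control \textbf{23} (1973), 407--438.

\bibitem{JR} P. Jenkins and J. Rouse, \emph{Bounds for coefficients of cusp forms and extremal lattices}, Bull. Lond. Math. Soc. \textbf{43} (2011), 927--938.

\bibitem{MOS} C. L. Mallows, A. M. Odlyzko, and N. J. A. Sloane, \emph{Upper bounds for modular forms, lattices, and codes}, J. Algebra \textbf{36} (1975), 68--76.

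\bibitem{MS} S. M\"oller and N. R. Scheithauer, \emph{Dimension formulae and generalised deep holes of the Leech lattice vertex operator algebra}, Ann. of Math. (2) \textbf{197} (2023), 221--288.

\bibitem{Neb72} G. Nebe, \emph{An even unimodular $72$-dimensional lattice of minimum $8$}, J. Reine Angew. Math. \textbf{673} (2012), 237--247.

\bibitem{Neb48} G. Nebe, \emph{A fourth extremal even unimodular lattice of dimension $48$}, Discrete Math. \textbf{331} (2014), 133--136.

\bibitem{Nor} S. Norton, \emph{A bound for the covering radius of the Leech lattice}, Proc. Roy. Soc. London Ser. A \textbf{380} (1982), 259--260.

\bibitem{RZ} H. Rademacher and H. S. Zuckerman, \emph{On the Fourier coefficients of certain modular forms of positive dimension}, Ann. of Math. (2) \textbf{39} (1938), 433--462.

\bibitem{Sie} C. L. Siegel, \emph{Berechnung von Zetafunktionen an ganzzahligen Stellen}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1969), 87--102.

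\bibitem{Ven} B. B. Venkov, \emph{Even unimodular extremal lattices}, Trudy Mat. Inst. Steklov. \textbf{165} (1984), 43--48.

\end{thebibliography}

\end{document}
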